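\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\dir}{\operatorname{dir}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[The exact size of $SL(2)$ Kakeya sets]{The exact size of Kakeya sets of horizontal and $SL(2)$ lines}
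\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kakeya sets of $SL(2)$ lines in $\R^3$ are known to have Hausdorff dimension $3$. We determine how small they can be. If $h$ is a gauge function with $h(r)/r^3$ non-increasing, then all such sets have positive $\cH^h$ measure if and only if
$$\int_0^1 \sqrt{r/h(r)}\,dr<\infty.$$
Their $\delta$-neighbourhoods have volume $\gtrsim(\log\frac1\delta)^{-2}$, and this bound is attained. The same lower bound is conjectured for all Kakeya sets in $\R^3$.

The lower bounds follow from results on $t$-dimensional families of horizontal lines in the first Heisenberg group, $1<t\le 2$. The main tool is an endpoint estimate, free of $\epsilon$-losses, for a restricted X-ray transform with respect to Frostman measures.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the size of unions of $SL(2)$ lines, measured more finely than by dimension. We use the terminology of F\"assler and Orponen \cite{FO}.

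\begin{definition}[$\cL_{SL(2)}$]
A line in $\R^3$ belongs to $\cL_{SL(2)}$ if it passes through the origin and lies in the $xy$-plane, or if it can be written as
\[ L_{v,w}:=(v_1,v_2,0)+\spa(w_1,w_2,1),\qquad v_1w_2-v_2w_1=1. \]
\end{definition}

For a family $\cL$ of lines, $\cup\cL$ is its union, and $\dir(\cL)\subset S^2$ is the set of unit vectors parallel to its members. The main theorem of \cite{FO} says that $\cup\cL$ has Hausdorff dimension $3$ whenever $\cL\subset\cL_{SL(2)}$ and $\cH^2(\dir(\cL))>0$. Harris \cite{Ha} showed that $\cup\cL$ can nevertheless have zero volume. To locate the threshold, we use the Hausdorff measures $\cH^h$ associated with the following functions.

\begin{definition}
A \emph{$t$-gauge} is a non-decreasing function $h\colon(0,1]\to(0,\infty)$ such that $h(0+)=0$ and $h(r)/r^{t+1}$ is non-increasing.
\end{definition}

Our main results are the next two theorems. We write $S^2_*:=S^2\setminus\{(0,0,\pm1)\}$ for the set of all directions of $SL(2)$ lines, $E(\delta)$ for the $\delta$-neighbourhood of $E$, and $|E|$ for Lebesgue measure. Hausdorff measures are Euclidean outer measures, so no measurability is assumed.

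\begin{thm}\label{mainSL}
Let $h$ be a $2$-gauge.
\begin{itemize}
\item[(a)] If $\int_0^1\sqrt{r/h(r)}\,dr<\infty$, then $\cH^h(\cup\cL)>0$ for every $\cL\subset\cL_{SL(2)}$ with $\cH^2(\dir(\cL))>0$.
\item[(b)] If $\int_0^1\sqrt{r/h(r)}\,dr=\infty$, then $\cH^h(\cup\cL)=0$ for some $\cL\subset\cL_{SL(2)}$ with $\dir(\cL)=S^2_*$.
\end{itemize}
\end{thm}

The choice $h(r)=r^{3-\epsilon}$ gives the theorem of \cite{FO}. If
\[ h(r)=r^3(\log\tfrac1r)^2(\log\log\tfrac1r)^{s} \]
for small $r$, then (a) applies for $s>2$, and (b) applies for $s\le2$.

\begin{thm}\label{mainMink}
\leavevmode
\begin{itemize}
\item[(a)] Let $\cL\subset\cL_{SL(2)}$ with $\cH^2(\dir(\cL))>0$, and let $K\subset\R^3$ contain a segment of positive length from every line in $\cL$. Then there is $c>0$ such that
\[ |K(\delta)|\ge c\,(\log\tfrac1\delta)^{-2},\qquad 0<\delta<\tfrac12. \]
\item[(b)] For every compact $D\subset S^2_*$, there are $C>0$ and a compact set $K\subset\R^3$, containing a unit segment of an $SL(2)$ line in each direction of $D$, such that
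\[ |K(\delta)|\le C(\log\tfrac1\delta)^{-2},\qquad 0<\delta<\tfrac12. \]
\end{itemize}
\end{thm}

The restriction on $D$ is unavoidable, since nearly vertical $SL(2)$ lines are far from the origin.

\begin{remark}
The theorem of \cite{FO} was obtained independently by Katz, Wu, and Zahl \cite{KWZ}. Later, Wang and Zahl \cite{WZ} proved the Kakeya set conjecture in $\R^3$, and a proof of the Kakeya maximal conjecture in $\R^3$ has been announced in \cite{OAI}. These results give $|K(\delta)|\ge c_\epsilon\delta^\epsilon$ for all $\epsilon>0$. To our knowledge, no lower bound by a power of $\log\frac1\delta$ was known, even for $SL(2)$ lines.

In the plane, the sharp bound is $(\log\frac1\delta)^{-1}$, by C\'ordoba \cite{Co} and Keich \cite{Ke}. Keich also found the critical Hausdorff gauge up to a power of $\log\log\frac1r$; see \cite{CYZ} for more on this. Kakeya sets in $\R^d$ with $|K(\delta)|\lesssim(\log\frac1\delta)^{1-d}$ were recently constructed by Fern\'andez-Delgado and de la Salle \cite{FS}, see also Altaf \cite{Al}. As discussed in \cite{FS}, this rate is conjectured to be optimal. Theorem \ref{mainMink} confirms the conjecture for $SL(2)$ lines, and shows that these lines already suffice to attain the rate. Our method does not apply to general Kakeya sets in $\R^3$.
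\end{remark}

As in \cite{FO}, we deduce the theorems above from more general ones about the \emph{horizontal lines} of the first Heisenberg group $\He$. These are the left translates of the lines through the origin in the $xy$-plane. We only need two facts about them. They form a family of non-vertical lines which is invariant under rotations about the $z$-axis, and those not parallel to the $xz$-plane are exactly the lines
\[ \ell_p:=\{(as+b,s,\tfrac b2s+c):s\in\R\},\qquad p=(a,b,c)\in\R^3. \]
For $P\subset\R^3$, let $\ell(P):=\{\ell_p:p\in P\}$. It is shown in \cite{FO} that $\cup\ell(P)$ has dimension $\min\{\dim_{\mathrm H}P+1,3\}$. For $\dim_{\mathrm H}P>1$, the lower bound has the following exact form.

\begin{thm}\label{main}
Let $1<t\le2$, and let $h$ be a $t$-gauge.
\begin{itemize}
\item[(a)] Suppose that
\begin{equation}\label{test} \int_0^1\Big(\frac r{h(r)}\Big)^{1/t}dr<\infty. \end{equation}
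If $P,E\subset\R^3$ satisfy $\cH^t(P)>0$, and $\cH^1(E\cap\ell_p)>0$ for all $p\in P$, then $\cH^h(E)>0$.
\item[(b)] If \eqref{test} fails, there is a compact set $P\subset\R^3$ with $\cH^t(P)>0$ and $\cH^h(\cup\ell(P))=0$.
\end{itemize}
\end{thm}

There is also a single-scale version. Below, $\cH^t_\infty$ is Hausdorff content.

\begin{thm}\label{mainVol}
Let $1<t\le2$, $\rho\ge1$, and $0<\delta<\frac12$. Let $P,E\subset B(0,\rho)$, and suppose that $\cH^1(E\cap\ell_p)\ge\lambda>0$ for all $p\in P$. Then
\[ |E(\delta)|\ge c_{t,\rho}\,\lambda^{t+1}\,\cH^t_\infty(P(\delta))\cdot
\begin{cases}\delta^{2-t},&1<t<2,\\ (\log\frac1\delta)^{-2},&t=2.\end{cases} \]
\end{thm}

\begin{remark}
Suppose that $\#(P\cap B(x,r))\le(r/\delta)^2$ for all $x\in\R^3$ and $r\ge\delta$. Then $\cH^2_\infty(P(\delta))\gtrsim\delta^2\#P$ by the mass distribution principle, so
\[ |E(\delta)|\gtrsim(\log\tfrac1\delta)^{-2}\lambda^3\cdot\delta^2\#P. \]
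In place of $(\log\frac1\delta)^{-2}\lambda^3$, the earlier bounds had $\delta^\epsilon\lambda^{M(\epsilon)}$ in \cite{KWZ}, $\delta^\epsilon\lambda^4$ in \cite{Ha}, and $\delta^\epsilon\lambda^3$ in the work of Green, Harris, and Ou \cite{GHO}. The power of $\lambda$ is optimal by \cite{Ha}, and the power of the logarithm is optimal by Proposition \ref{examples} below.
\end{remark}

\subsection{An application to Nikodym sets}

Call $N\subset\R^3$ a \emph{horizontal Nikodym set} if every point in some set of positive volume lies on a horizontal line which shares a segment of positive length with $N$. These sets have dimension $3$ by \cite{FO}.

\begin{cor}
Let $h$ be a $2$-gauge with $\int_0^1\sqrt{r/h(r)}\,dr<\infty$. Then $\cH^h(N)>0$ for every horizontal Nikodym set $N$.
\end{cor}

\begin{proof}
Let $P:=\{p:\cH^1(N\cap\ell_p)>0\}$. After rotating $N$ by $90^\circ$ about the $z$-axis if necessary, $\cup\ell(P)$ is not Lebesgue null. This union is a locally Lipschitz image of $P\times\R$, so $\cH^2(P)>0$. Now apply Theorem \ref{main}(a).
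\end{proof}

\subsection{Ingredients of the proofs}

The point-line duality in \cite{FO} relates horizontal lines to the restricted projections studied by Gan, Guo, Guth, Harris, Maldague, and Wang \cite{G6}. We work with the adjoint operator, a restricted X-ray transform. The key result is Theorem \ref{xray}, a bound at the critical exponent for one Littlewood--Paley piece of this operator. The logarithms and the condition \eqref{test} only arise when the pieces are summed.

To prove Theorem \ref{xray}, we decompose the frequencies according to their distance from the light cone, as in Pramanik and Seeger \cite{PS} and in \cite{G6}. Each part is then estimated \emph{beyond} the critical exponent, and without $\epsilon$-losses, so that Bourgain's summation trick \cite{Bo} applies. We first go beyond the critical exponent with an $\epsilon$-loss. This uses refined decoupling (see \cite{GIOW}), together with a bootstrapping argument related to the treatment of heavy planks in \cite{G6}. We then remove the loss by a bilinear argument in the spirit of Tao, Vargas, and Vega \cite{TVV}. The required gain comes from Wolff's bilinear cone theorem, which Erdo\u{g}an \cite{Er} applied earlier to fractal measures. Besides textbook facts, the proofs rely only on Wolff's theorem and the Bourgain--Demeter decoupling theorem.

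The examples combine a digit construction like that of Keich \cite{Ke} with the planks used in the examples of Harris \cite{Ha}.

Implicit constants in $\lesssim$ may depend on $t$, $\rho$, $\epsilon$, and Lebesgue exponents. They never depend on scales, measures, or the functions being estimated.

\section{Proofs concerning $SL(2)$ lines}

Here we derive Theorems \ref{mainSL} and \ref{mainMink} from the results on horizontal lines. Let $\Xi(x,y,z):=(x,y,z/2)$. As observed in \cite{FO}, the substitution $s=v_2+rw_2$ shows that
\begin{equation}\label{dictionary}
\Xi(L_{v,w})=\ell_{(a,b,c)},\qquad (a,b,c)=\Big(\frac{w_1}{w_2},\frac1{w_2},-\frac{v_2}{2w_2}\Big),
\end{equation}
whenever $w_2\ne0$. Every $(a,b,c)$ with $b\neq0$ occurs in this way, and $\Xi^{-1}(\ell_{(a,b,c)})$ is parallel to $(a,1,b)$.

Call a compact set $P\subset\R^3$ \emph{full} if $\{(a,b):(a,b,c)\in P\}+\Z^2=\R^2$. The following complement to Theorem \ref{main}(b) is proved in Section \ref{s:examples}.

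\begin{proposition}\label{examples}
For $t=2$, the set $P$ in Theorem \ref{main}(b) can be chosen to be full. There is also a full set $P$ such that $E:=(\cup\ell(P))\cap\{|y|\le1\}$ satisfies $|E(\delta)|\lesssim(\log\frac1\delta)^{-2}$ for all $0<\delta<\frac12$.
\end{proposition}

A $t$-gauge satisfies $h(2r)\le2^{t+1}h(r)$, so locally Lipschitz maps preserve $\cH^h$ null sets. We use this without further comment.

\begin{proof}[Proof of Theorems \ref{mainSL} and \ref{mainMink}]
We begin with the parts (a). Discard from $\cL$ the lines to which \eqref{dictionary} does not apply; their directions lie on two great circles. Then $\Xi(\cL)=\ell(P)$ for some $P\subset\R^3$. Since $\dir(\cL)$ is covered by two Lipschitz images of $P$, we have $\cH^2(P)>0$. So Theorem \ref{mainSL}(a) follows from Theorem \ref{main}(a).

If $K$ is as in Theorem \ref{mainMink}(a), countable subadditivity gives $\rho\geq 1$, $\lambda>0$, and $P'\subset P\cap B(0,\rho)$ such that $\cH^2_\infty(P')>0$ and $\cH^1(\Xi(K)\cap B(0,\rho)\cap\ell_p)\ge\lambda$ for all $p\in P'$. Theorem \ref{mainVol} now gives the claim.

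For the parts (b), let $P$ be the relevant set from Proposition \ref{examples}. Translating $P$ by $(a_0,b_0,0)$ transforms $\cup\ell(P)$ by the affine map
\[ (x,y,z)\mapsto(x+a_0y+b_0,\,y,\,z+b_0y/2). \]
The $SL(2)$ lines $\Xi^{-1}(\ell_p)$, where $p=(a,b,c)\in P+(\Z^2\times\{0\})$ and $b\ne0$, attain every direction $e\in S^2$ with $e_2e_3\ne0$. Their rotations by $90^\circ$ about the $z$-axis are $SL(2)$ lines, and attain every direction with $e_1e_3\ne0$. Let $\cL$ consist of these two families, and of the lines through the origin in the $xy$-plane. Then $\dir(\cL)=S^2_*$.

In Theorem \ref{mainSL}(b), the divergence of the integral forces $\liminf_{r\to0}h(r)/r^2=0$, so planes are $\cH^h$ null. Thus $\cup\cL$ is a countable union of $\cH^h$ null sets.

In Theorem \ref{mainMink}(b), the quantity $\max\{|e_1|,|e_2|\}$ is bounded away from zero on $D$, so only finitely many translates of $P$ are needed. We may therefore take $K$ to be the union of the closed unit disc in the $xy$-plane and finitely many invertible affine images of $E$.
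\end{proof}

\section{Proofs concerning horizontal lines}

From now on, we identify $p=(a,b,c)\in\R^3$ with the polynomial $p(y)=\frac a2y^2+by+c$. The diffeomorphism $\Phi(x,y,z):=(y,z+\frac12xy,x)$ of $\R^3$ maps $\ell_p$ onto the curve
\[ \Gamma_p:=\{(y,p(y),p'(y)):y\in\R\}. \]
For a bounded, integrable Borel function $F=F(y,u)$ on $[0,1]\times\R^2$, define
\[ \cR F(p):=\int_0^1F(y,p(y),p'(y))\,dy. \]

Fix a smooth radial $\zeta\colon\R^2\to[0,1]$ with $\zeta(\eta)=1$ for $|\eta|\le1$ and $\zeta(\eta)=0$ for $|\eta|\ge2$. For $j\in\Z$, let $S_j$ be the Fourier multiplier with symbol $\zeta(2^{-j}\eta)$, acting only on the variable $u\in\R^2$. Put $\Delta_j:=S_j-S_{j-1}$ and $\Delta:=\Delta_0$. With $F^{(j)}(y,u):=F(y,2^{-j}u)$, we have
\begin{equation}\label{scaling}
\cR\Delta_jF(p)=\cR\Delta F^{(j)}(2^jp)\quad\text{and}\quad\|F^{(j)}\|_q^q=2^{2j}\|F\|_q^q.
\end{equation}

Let $\cM_t$ be the class of Borel measures $\mu$ on $\R^3$ such that $\mu(B(x,r))\le r^t$ for all $x\in\R^3$ and all $r\ge1$. Note that $\cM_t\subset\cM_2$ for $t\le2$. We write $\|\mu\|:=\mu(\R^3)$. The next theorem is proved in Section \ref{s:xray}.

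\begin{thm}\label{xray}
Let $1<t\le2$, let $\mu\in\cM_t$ be finite, and let $|F|\le1$. Then
\[ \int|\cR\Delta F|\,d\mu\lesssim\|\mu\|^{t/(t+1)}\|F\|_2^{2/(t+1)}. \]
\end{thm}

\subsection{Lower bounds}

Theorems \ref{main}(a) and \ref{mainVol} both follow from one estimate for coverings.

\begin{proposition}\label{cover}
Let $1<t\le2$ and $\rho\ge1$. Let $(d_n)_{n\ge0}$ be positive numbers with
\[ d_n\le d_{n+1}\le3d_n\quad\text{and}\quad\Lambda:=\sum_{n\ge0}\big(2^{n(2-t)}/d_n\big)^{1/t}<\infty. \]
Let $U$ be a countable union of open balls $B_i$ with radii $2^{-n_i}$, where the $n_i\ge0$ are integers. If $P\subset B(0,\rho)$, and $\cH^1(U\cap B(0,\rho)\cap\ell_p)\ge\lambda>0$ for all $p\in P$, then
\[ \sum_i2^{-3n_i}d_{n_i}\gtrsim\Lambda^{-t}\lambda^{t+1}\cH^t_\infty(P). \]
\end{proposition}

\begin{proof}
Let $\Psi$ be $\Phi$ followed by $(y,u_0,u_1)\mapsto(\frac{y+\rho}{2\rho},u_0,2\rho u_1)$. Then $\Psi(\ell_p)=\Gamma_{\tilde p}$, where $\tilde p(y)=p(2\rho y-\rho)$. The map $p\mapsto\tilde p$ is linear and invertible.

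We may assume that each $B_i$ meets $B(0,\rho)$. Choose $O(2^{n_i})$-Lipschitz functions $0\le F_i\le1$, equal to $1$ on $\Psi(B_i)$, with compact supports of measure $\lesssim2^{-3n_i}$. The function $\cR(\sup_iF_i)$ is lower semicontinuous, and it is $\gtrsim\lambda$ at $\tilde p$ for all $p\in P$. Hence it is $\gtrsim\lambda$ on a bounded open set containing these points. Frostman's lemma \cite[Theorem 8.8]{Ma} gives a measure $\mu$ on this open set such that
\[ \cH^t_\infty(P)\lesssim\|\mu\|\le1\quad\text{and}\quad\mu(B(x,r))\le r^t\text{ for all }x\in\R^3,\ r>0. \]
By monotone convergence, some finite maximum $F:=\max_{i\le k}F_i$ satisfies $\int\cR F\,d\mu\gtrsim\lambda\|\mu\|$. We restrict all functions to $[0,1]\times\R^2$.

Let $H_0:=S_0F$, let $H_j:=\Delta_jF$ for $j\ge1$, and put $e_j:=\|H_j\|_2^2$. Then $|H_j|\lesssim1$, and $F=\sum_{j\geq 0} H_j$ with uniform convergence, because $F$ is Lipschitz. We claim that
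\begin{equation}\label{onepiece}
\int|\cR H_j|\,d\mu\lesssim\|\mu\|^{t/(t+1)}\big(2^{j(2-t)}e_j\big)^{1/(t+1)},\qquad j\ge0.
\end{equation}
For $j=0$, Bernstein's inequality in $u$ gives $|\cR H_0|\lesssim\min\{1,e_0^{1/2}\}\le e_0^{1/(t+1)}$, which suffices. For $j\ge1$, write $H_j=\sum_{|m-j|\le1}\Delta_mH_j$. The push-forward of $2^{mt}\mu$ under $p\mapsto2^mp$ lies in $\cM_t$. So Theorem \ref{xray} and \eqref{scaling} give
\[ 2^{mt}\int|\cR\Delta_mH_j|\,d\mu\lesssim(2^{mt}\|\mu\|)^{t/(t+1)}(2^{2m}e_j)^{1/(t+1)}, \]
and \eqref{onepiece} follows. Summing \eqref{onepiece} with H\"older's inequality, we find
\begin{equation}\label{afterHolder}
\lambda^{t+1}\|\mu\|\lesssim\Lambda^t\sum_{j\ge0}d_je_j.
\end{equation}

For $n\ge1$, Plancherel's theorem and the inequality $|\max_i x_i-\max_i x_i'|^2\le\sum_i|x_i-x_i'|^2$ yield
\[ \sum_{j\ge n}e_j\lesssim\sup_{|u|\le2^{-n}}\|F(\cdot,\cdot+u)-F\|_2^2\lesssim\sum_i2^{-3n_i}\min\{1,4^{n_i-n}\}. \]
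The resulting bound also holds for $n=0$, since $\sum_je_j\lesssim\|F\|_2^2$. With $d_{-1}:=0$, we obtain
\begin{align*}
\sum_{j\ge0}d_je_j&=\sum_{n\ge0}(d_n-d_{n-1})\sum_{j\ge n}e_j\\
&\lesssim\sum_i2^{-3n_i}\Big(d_{n_i}+\sum_{n>n_i}4^{n_i-n}d_n\Big)\lesssim\sum_i2^{-3n_i}d_{n_i}.
\end{align*}
Together with \eqref{afterHolder}, this proves the proposition.
\end{proof}

For a $t$-gauge $h$, write $\varphi_n:=2^{n(t+1)}h(2^{-n})$. This sequence is non-decreasing, and \eqref{test} is equivalent to $\sum_n\varphi_n^{-1/t}<\infty$.

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $\tilde\varphi_n:=\min_{0\le m\le n}(\frac32)^{n-m}\varphi_m$. Then $\tilde\varphi_n\le\varphi_n$ and $\tilde\varphi_n\le\tilde\varphi_{n+1}\le\frac32\tilde\varphi_n$. Moreover,
\[ \sum_n\tilde\varphi_n^{-1/t}\le\sum_m\varphi_m^{-1/t}\sum_{n\ge m}(\tfrac23)^{(n-m)/t}<\infty. \]
Thus $d_n:=2^{n(2-t)}\tilde\varphi_n$ is admissible in Proposition \ref{cover}, and $2^{-3n}d_n\le h(2^{-n})$.

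Passing to a subset of $P$, we may assume that $P\subset B(0,\rho)$, $\cH^t_\infty(P)>0$, and $\cH^1(E\cap B(0,\rho)\cap\ell_p)\ge\lambda>0$ for all $p\in P$. Proposition \ref{cover} then bounds $\sum_ih(2^{-n_i})$ away from zero, uniformly over all covers of $E$ by open balls of radii $2^{-n_i}\le1$. Since $h$ is doubling, $\cH^h(E)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainVol}]
If $C=C(\rho)$ is large enough, then $\cH^1(E(C\delta)\cap\ell_p)\gtrsim\lambda$ for all $p\in P(\delta)$. Let $2^{-N}\le\delta<2^{1-N}$, and cover $E(C\delta)$ by $\lesssim\delta^{-3}|E(\delta)|$ open balls of radius $2^{-N}$. Apply Proposition \ref{cover} to $P(\delta)$, with $\rho+C$ in place of $\rho$, and with $d_n:=\max\{1,3^{n-N}\}$. It remains to note that $\Lambda\lesssim N$ if $t=2$, and $\Lambda\lesssim2^{N(2-t)/t}$ if $t<2$.
\end{proof}

\subsection{Examples}\label{s:examples}

One construction gives all the examples.

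\begin{lemma}\label{construction}
Let $1<t\le2$, and let $\mathcal N\subset\{10,11,\dots\}$. For $m\in\mathcal N$, let $J_m\subset[-m,m]$ be a closed interval of length $\lambda_m\in[m^{-2},2]$. Then there is a compact set $P\subset\R^3$ with $\cH^t(P)>0$, which is full if $t=2$, and which has the following property.

Let $m\in\mathcal N$, $N:=2^m$, and $\rho\ge1$. Then the part of $\bigcup_{p\in P}\Gamma_p$ where $y\in J_m\cap[-\rho,\rho]$ has a cover consisting, for each integer $n\in[\frac54N,\frac74N)$, of
\[ \lesssim(\lambda_m/N)^{t+1}2^{n(t+1)} \]
balls of diameter $2^{-n}$.
\end{lemma}

\begin{proof}
We first define real numbers $\alpha_i,\beta_i$ for $i\ge1$. Given $m\in\mathcal N$ and $N=2^m$, choose the integer $l$ such that $\sigma:=2^{-l}\in[2\lambda_m/N,4\lambda_m/N)$. Then $0<l\le2m\le N/8$. Put
\[ y_n:=\min J_m+\sigma(n-\tfrac54N),\qquad n\in\Z. \]
(The dependence of $l,\sigma,y_n$ on $m$ is not displayed.) The intervals $[y_n,y_n+\sigma]$ with $\frac54N\le n<\frac74N$ cover $J_m$. Set
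\[ \alpha_i:=y_{i+2l}\quad\text{and}\quad\beta_i:=y_{i+l},\qquad N\le i<2N. \]
These numbers have absolute value at most $m+8\le i$. For the indices $i$ not obtained from any $m\in\mathcal N$, let $\alpha_i=\beta_i=0$.

Choose $\mathcal I\subset\{1,2,\dots\}$ with $\#(\mathcal I\cap[1,n])=\lfloor(t-1)n\rfloor$ for all $n\geq 1$. Let $P$ be the compact set of all polynomials
\begin{equation}\label{digits}
p(y)=\sum_{i\ge1}2^{-i}\varepsilon_i(y-\alpha_i)^2+\sum_{i\in\mathcal I}2^{-i}\varepsilon_i'(y-\beta_i),\qquad\varepsilon_i,\varepsilon_i'\in\{0,1\}.
\end{equation}
The set $Z:=\{\sum_{i\in\mathcal I}2^{-i}\varepsilon'_i\}$ has $\cH^{t-1}(Z)>0$ by the mass distribution principle, and $Z=[0,1]$ if $t=2$. The coordinate $a=2\sum_i2^{-i}\varepsilon_i$ takes every value in $[0,2]$, and for fixed $(\varepsilon_i)$, the coordinate $b$ ranges over a translate of $Z$. So $\cH^t(P)>0$ by \cite[Theorem 7.7]{Ma}, and $P$ is full if $t=2$.

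Now fix $m\in\mathcal N$ and $n\in[\frac54N,\frac74N)$, and let $\delta:=2^{-n}$. Write $p=p_0+p_1$, where $p_0$ consists of the terms with $i<n-2l$ in the first sum of \eqref{digits}, and the terms with $i<n-l$ in the second. The number of possible polynomials $p_0$ is at most
\[ 2^{n-2l}\,2^{(t-1)(n-l)}=\sigma^{t+1}\delta^{-t}. \]

Let $y\in[y_n,y_n+\sigma]\cap[-\rho,\rho]$ and $k\ge0$, and note that $n-2l\ge N$. If $i=n-2l+k<2N$, then $2^{-i}=2^{-k}\delta\sigma^{-2}$ and $|y-\alpha_i|\le(k+1)\sigma$. If $i=n-l+k<2N$, then $2^{-i}=2^{-k}\delta\sigma^{-1}$ and $|y-\beta_i|\le(k+1)\sigma$. The terms with $i\ge2N$ contribute $\lesssim N^22^{-2N}\lesssim\delta$ to both $p_1(y)$ and $p_1'(y)$. Therefore
\[ |p_1(y)|\lesssim\delta\quad\text{and}\quad|p_1'(y)|\lesssim\delta/\sigma. \]
The coefficients of $p_0$ are uniformly bounded. So, for fixed $p_0$, the points $(y,p(y),p'(y))$ with $y$ as above can be covered by $\lesssim(\sigma/\delta)\cdot\sigma^{-1}=\delta^{-1}$ balls of diameter $\delta$. In total, we use $\lesssim\sigma^{t+1}\delta^{-t-1}$ such balls.
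\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b) and Proposition \ref{examples}]
Assume that $\sum_n\varphi_n^{-1/t}=\infty$, and let
\[ s_m:=\min\{1,2^m\varphi_{2^{m+1}}^{-1/t}\},\qquad\lambda_m:=\frac{s_m}{s_1+\dots+s_m}. \]
Cauchy condensation gives $\sum_ms_m=\infty$. By the Abel--Dini theorem,
\[ \sum_m\lambda_m=\infty\quad\text{and}\quad\sum_m\lambda_m^{t+1}s_m^{-t}=\sum_m\frac{s_m}{(s_1+\dots+s_m)^{t+1}}<\infty. \]
Let $\mathcal N:=\{m\ge10:\lambda_m\ge m^{-2}\}$, so that still $\sum_{m\in\mathcal N}\lambda_m=\infty$. Place the intervals $J_m$, $m\in\mathcal N$, end to end so that they cover first $[-1,1]$, then $[-2,2]$, and so on. Then $J_m\subset[-m,m]$, and each real number lies in infinitely many $J_m$.

Let $P$ be given by Lemma \ref{construction}. For the cover associated with $m$, the sum of $h(\operatorname{diam}B)$ over all balls $B$ is
\[ \lesssim N(\lambda_m/N)^{t+1}\varphi_{2N}\le\lambda_m^{t+1}s_m^{-t}. \]
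For every $m_0$, the covers with $m\ge m_0$ together cover $\bigcup_{p\in P}\Gamma_p\cap\{|y|\le\rho\}$. Hence this set is $\cH^h$ null. Letting $\rho\to\infty$ and applying $\Phi^{-1}$, we get $\cH^h(\cup\ell(P))=0$. This proves Theorem \ref{main}(b) and the first claim of Proposition \ref{examples}.

For the second claim, apply the lemma with $t=2$, and $J_m=[-1,1]$ for all $m\ge10$. Given a small $\delta>0$, let $N=2^m$ be maximal with $2^{-2N}\ge\delta$. All the balls in the cover associated with $m$ have diameter at least $\delta$. So the $\delta$-neighbourhood of $\Phi(E)$ has volume $\lesssim N\cdot N^{-3}\lesssim(\log\frac1\delta)^{-2}$. The claim follows, as $\Phi$ is bi-Lipschitz on bounded sets.
\end{proof}

\section{Proofs concerning the X-ray transform}\label{s:xray}

It remains to prove Theorem \ref{xray}.

\subsection{Planks and the light cone}

For $\sigma\in\{1,\frac12,\frac14,\dots\}$, let $\cD_\sigma$ be the family of dyadic subintervals of $[0,1]$ of length $\sigma$. For any interval $I\subset[0,1]$ with left endpoint $y_I$, define a linear map $L_I$ on $\R^3$ by $(L_Ip)(y):=p(y_I+|I|y)$. In coordinates,
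\[ L_Ip=(|I|^2p'',\,|I|p'(y_I),\,p(y_I)),\qquad\det L_I=|I|^3. \]
Let $|p|_I:=|L_Ip|$. If $J\subset I$, then $L_J=L_{J'}L_I$, where $J'=(J-y_I)/|I|\subset[0,1]$. In particular $|p|_J\lesssim|p|_I$.

A ball of radius $r$ in the norm $|\cdot|_I$ is a plank of dimensions roughly $r\times r|I|^{-1}\times r|I|^{-2}$. It can be covered by $\lesssim|I|^{-1}$ Euclidean balls of radius $r/|I|$. Consequently, for an absolute constant $c>0$,
\begin{equation}\label{invariance}
\mu\in\cM_t\quad\Longrightarrow\quad c|I|^{t+1}(L_I)_\sharp\mu\in\cM_t.
\end{equation}

Let $\gamma(y):=(y^2/2,y,1)$, so that $p(y)=\langle p,\gamma(y)\rangle$ and $\gamma''=(1,0,0)$. Each $\xi\in\R^3$ with $\xi_3\ne0$ has a unique representation $\xi=\xi_3(\gamma(\omega)+\kappa\gamma'')$. In these coordinates, define
\begin{align*}
\Theta&:=\{\tfrac18\le|\xi_3|\le8,\ -1\le\omega\le2,\ |\kappa|\le1\},\\
\Theta'&:=\{\tfrac14\le|\xi_3|\le4,\ -\tfrac12\le\omega\le\tfrac32,\ |\kappa|\le\tfrac12\}.
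\end{align*}
The set $\Theta_I:=L_I^{T}\Theta$ is given by $\frac18\le|\xi_3|\le8$, $\omega\in3I$, and $|\kappa|\le|I|^2$. Thus $\Theta_J\subset\Theta_I$ for $J\subset I$. The sets $\Theta_\tau$, $\tau\in\cD_\sigma$, have bounded overlap. They are the usual $1\times\sigma\times\sigma^2$ planks along both halves of the cone $\xi_2^2=2\xi_1\xi_3$, which is a rotated light cone.

We quote two theorems, transferred to this piece of the cone. Write $\Theta_\tau^+$ for the $|\tau|^2/100$-neighbourhood of $\Theta_\tau$.

\begin{thm}[Bourgain--Demeter {\cite[Theorem 1.2]{BD}}]\label{BD}
If $f_\tau$ has Fourier support in $\Theta^+_\tau$ for each $\tau\in\cD_\sigma$, then for all $\epsilon>0$,
\[ \Big\|\sum_\tau f_\tau\Big\|_6^6\lesssim\sigma^{-\epsilon}\Big(\sum_\tau\|f_\tau\|_6^2\Big)^3. \]
\end{thm}

\begin{thm}[Wolff \cite{Wo}]\label{Wolff}
There is an absolute integer $l_0\ge1$ with the following property. Let $\sigma\le2^{-l_0}$, and let $I,I'\in\cD_{1/4}$ be distinct and non-adjacent. Suppose that $f,g$ have Fourier supports in $\bigcup_{\tau\subset I}\Theta^+_\tau$ and $\bigcup_{\tau\subset I'}\Theta^+_\tau$, respectively, where $\tau\in\cD_\sigma$. Then
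\[ \|fg\|_r\lesssim\sigma^2\|f\|_2\|g\|_2,\qquad r>\tfrac53. \]
\end{thm}

Wolff's theorem is usually stated as an $L^2\times L^2\to L^r$ extension estimate for two angularly separated pieces of the cone. The form above follows by foliating the Fourier supports with translates of the cone by $s\gamma''$, $|s|\lesssim\sigma^2$, and using the Minkowski and Cauchy--Schwarz inequalities in $s$.

We also record two standard devices. First, let $\mu\in\cM_2$ and $1\le q<\infty$. If $f$ is bounded and has Fourier support in $B(0,100)$, and $V>0$ satisfies $V(p+x)\lesssim(1+|x|)^{20}V(p)$, then
\begin{equation}\label{locconst}
\int|f|^qV\,d\mu\lesssim\int|f|^qV\,dp.
\end{equation}
Indeed, $|f|^q\lesssim|f|^q*|\phi|$ for a fixed Schwartz function $\phi$, and $\int|\phi(p-x)|V(p)\,d\mu(p)\lesssim V(x)$.

Second, fix a Schwartz function $\chi$ with Fourier support in $B(0,\frac1{100})$ and $|\chi|\ge1$ on $[-1,1]^3$. For a cube $Q$ with centre $c_Q$ and side $s$, put $\chi_Q(p):=\chi((p-c_Q)/s)$.

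\subsection{Reduction to an estimate for planks}

Fix a Schwartz function $\psi$ such that $\hat\psi$ is supported in $\Theta$ and equals $1$ on $\Theta'$. For $\tau\in\cD_\sigma$, let $\psi_\tau:=\sigma^3\psi\circ L_\tau$. Then $\hat\psi_\tau$ is supported in $\Theta_\tau$ and equals $1$ on $L_\tau^T\Theta'$. For a family $G=(G_\tau)_{\tau\in\cD_\sigma}$ of functions on $\R^3$, define
\[ T_\sigma G:=\sum_{\tau\in\cD_\sigma}\psi_\tau*G_\tau\quad\text{and}\quad\|G\|_q^q:=\sum_{\tau\in\cD_\sigma}\|G_\tau\|_q^q. \]

\begin{proposition}\label{planks}
For each $1<t\le2$, there is an exponent $q_t>t+1$ such that
\[ \int|T_\sigma G|^q\,d\mu\lesssim\sigma^{2-t}\|G\|_q^q,\qquad\mu\in\cM_t,\quad2\le q\le q_t. \]
\end{proposition}

The next lemma connects $T_\sigma$ with the X-ray transform.

\begin{lemma}\label{transfer}
There is a pointwise decomposition $\cR\Delta F=g+\sum_{\sigma}T_\sigma G^\sigma$, where $\sigma$ runs over $\{1,\frac12,\frac14,\dots\}$, such that for $2\le q<\infty$ and $\mu\in\cM_2$,
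\[ \|g\|_{L^q(\mu)}\lesssim\|F\|_q\quad\text{and}\quad\|G^\sigma\|_q^q\lesssim\sigma^{q-3}\|F\|_q^q. \]
\end{lemma}

\begin{proof}
Let $m(\eta)$, $\eta=(\eta_0,\eta_1)$, be the symbol of $\Delta$; it is supported where $\frac12\le|\eta|\le2$. Choose a smooth $\vartheta\ge0$, supported where $\frac1{64}\le|s|\le\frac1{16}$, with $\sum_{k\in\Z}\vartheta(2^ks)=1$ for $s\ne0$. Put $m_\sigma(\eta):=m(\eta)\vartheta(\eta_1/\sigma)$. For $\eta_1\neq0$, we have $m=m_*+\sum_{\sigma\le1}m_\sigma$, where $m_*$ is smooth and supported where $|\eta_1|\ge\frac1{32}$. The inverse Fourier transforms of $m_*$ and $m_\sigma$ are uniformly bounded in $L^1(\R^2)$.

Let $\hat F$ be the Fourier transform of $F$ in $u$, and let $\xi(y,\eta):=\eta_0\gamma(y)+\eta_1\gamma'(y)$. For $\tau\in\cD_\sigma$, define
\[ G^\sigma_\tau(p):=\int_\tau\int m_\sigma(\eta)\hat F(y,\eta)e^{2\pi i\langle p,\xi(y,\eta)\rangle}\,d\eta\,dy. \]
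Define $g$ by the same formula, with $m_*$ and $[0,1]$ in place of $m_\sigma$ and $\tau$. Since $\langle p,\xi(y,\eta)\rangle=\eta_0p(y)+\eta_1p'(y)$, dominated convergence gives $\cR\Delta F=g+\sum_\sigma\sum_\tau G_\tau^\sigma$.

On the support of $m_\sigma$, we have $\frac14\le|\eta_0|\le2$, and $s:=\eta_1/\eta_0$ satisfies $|s|\le\sigma/4$. Hence
\[ \xi(y,\eta)=\eta_0\big(\gamma(y+s)-\tfrac12s^2\gamma''\big)\in L_\tau^T\Theta',\qquad y\in\tau. \]
It follows that $G^\sigma_\tau=\psi_\tau*G^\sigma_\tau$, and $\sum_\tau G^\sigma_\tau=T_\sigma G^\sigma$.

The kernel bound gives $\|G^\sigma_\tau\|_\infty\lesssim\sigma\|F\|_{L^\infty(\tau\times\R^2)}$. The map $(y,\eta)\mapsto\xi(y,\eta)$ has Jacobian $|\eta_1|$. It is at most two-to-one on $\{\eta_1\ne0\}$, because $\eta_0=\xi_3$, $\eta_1^2=\xi_2^2-2\xi_1\xi_3$, and $y$ is determined by $\xi$ and $\eta$. By Plancherel's theorem, $\|G_\tau^\sigma\|_2^2\lesssim\sigma^{-1}\|F\|^2_{L^2(\tau\times\R^2)}$. Interpolating, and summing over $\tau$, we get the bound for $G^\sigma$. In the same way $\|g\|_q\lesssim\|F\|_q$, and \eqref{locconst} applies to $g$.
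\end{proof}

\begin{proof}[Proof of Theorem \ref{xray}, assuming Proposition \ref{planks}]
We may assume that $\mu$ and $F$ are non-zero. Define $\sigma_0>0$ by $\sigma_0^{t+1}=\|F\|_2^2/\|\mu\|$. For $2\le q\le q_t$, we have $\|F\|_q^q\le\|F\|_2^2$. So H\"older's inequality, Proposition \ref{planks}, and Lemma \ref{transfer} give
\[ \int|T_\sigma G^\sigma|\,d\mu\lesssim\|\mu\|^{1-1/q}\big(\sigma^{q-t-1}\|F\|_2^2\big)^{1/q}=\sigma_0\|\mu\|\Big(\frac\sigma{\sigma_0}\Big)^{1-(t+1)/q}. \]
The function $g$ obeys the same bound with $\sigma=1$. We use $q=2$ for $\sigma\ge\sigma_0$, and $q=q_t$ for $\sigma<\sigma_0$. Since $2<t+1<q_t$, both geometric series converge, and $\int|\cR\Delta F|\,d\mu\lesssim\sigma_0\|\mu\|$, as claimed.
\end{proof}

\subsection{An estimate with an $\epsilon$-loss}

By \eqref{invariance}, $\int|\psi_\tau(p-x)|\,d\mu(p)\lesssim\sigma^{2-t}$ for all $x$. Hence
\begin{equation}\label{L1}
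\int|T_\sigma G|\,d\mu\lesssim\sigma^{2-t}\|G\|_1,\qquad\mu\in\cM_t.
\end{equation}
We will interpolate \eqref{L1} with restricted weak type bounds, using the Marcinkiewicz theorem in the form \cite[Chapter V, Theorem 3.15]{SW}.

Call $G$ \emph{normalised} if $\|G\|_1<\infty$ and $|G_\tau|\le1$ for all $\tau$. For such $G$, we write
\[ f_\tau:=\psi_\tau*G_\tau,\qquad f_I:=\sum_{\tau\subset I}f_\tau,\qquad f:=T_\sigma G. \]
With $W(x):=(1+|x|)^{-10}$, we also define
\[ a_\tau:=|G_\tau|*(\sigma^3W\circ L_\tau)\quad\text{and}\quad A:=\sum_{\tau\in\cD_\sigma}a_\tau. \]
These functions satisfy
\begin{equation}\label{weights}
|f_\tau|\lesssim a_\tau\lesssim1,\qquad\int a_\tau\lesssim\|G_\tau\|_1,\qquad a_\tau(p+x)\le(1+|x|_\tau)^{10}a_\tau(p).
\end{equation}
Intervals on which $G$ vanishes identically are omitted from all sums, so the weights below are strictly positive.

The first lemma is a weighted version of the refined decoupling inequality for the cone in \cite{G6}. Weighted formulations for curves appear in \cite{CLPY}. We include a proof of the form we need.

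\begin{lemma}\label{refined}
If $G$ is normalised, $\mu\in\cM_2$, and $\epsilon>0$, then
\[ \int|f|^6A^{-2}\,d\mu\lesssim\sigma^{-\epsilon}\|G\|_1. \]
\end{lemma}

\begin{proof}
By \eqref{locconst} and \eqref{weights}, it suffices to bound the integral with respect to Lebesgue measure. Let $K$ be a large power of $2$, and set
\[ \tilde a_\tau(p):=\sup_x\frac{a_\tau(p+x)}{(1+K^{-2}|x|_\tau)^{10}},\qquad A_I:=\sum_{\tau\subset I}\tilde a_\tau. \]
Then $a_\tau\le\tilde a_\tau\le K^{20}a_\tau$. Also, with an absolute implicit constant,
\begin{equation}\label{slow}
A_J(p+x)\lesssim(1+K^{-2}|x|_I)^{10}A_J(p),\qquad J\subset I.
\end{equation}
Let $I$ be a dyadic interval with $|I|\ge K\sigma$, and let $J$ run over its dyadic subintervals of length $|I|/K$. We claim that
\begin{equation}\label{onestep}
\int|f_I|^6A_I^{-2}\le C_\epsilon K^{\epsilon/2}\sum_J\int|f_J|^6A_J^{-2},
\end{equation}
where $C_\epsilon$ does not depend on $K$.

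We will only use \eqref{slow}, and the fact that $f_J$ has Fourier support in $\Theta_J$. So, after a change of variables by $L_I$, we may assume that $I=[0,1]$. Tile $\R^3$ by cubes $Q$ of side $K^2$. The function $\chi_Qf_J$ has Fourier support in $\Theta_J^+$. By \eqref{slow}, Theorem \ref{BD}, and H\"older's inequality with $A_I=\sum_JA_J$,
\begin{align*}
\int_Q|f_I|^6A_I^{-2}&\lesssim K^{\epsilon/2}A_I(c_Q)^{-2}\Big(\sum_J\|\chi_Qf_J\|_6^2\Big)^3\\
&\le K^{\epsilon/2}\sum_JA_J(c_Q)^{-2}\|\chi_Qf_J\|_6^6.
\end{align*}
By \eqref{slow} and the decay of $\chi$, we have $\sum_QA_J(c_Q)^{-2}|\chi_Q|^6\lesssim A_J^{-2}$. Summing over $Q$ proves \eqref{onestep}.

Now fix $K$ so large that $C_\epsilon\le K^{\epsilon/2}$. Starting from $[0,1]$, iterate \eqref{onestep} until the intervals are shorter than $K\sigma$. This takes at most $\log_K(1/\sigma)$ steps. For the final intervals, use $|f_I|^6A_I^{-2}\le K^5\sum_{\tau\subset I}|f_\tau|^6a_\tau^{-2}$. In view of \eqref{weights}, we arrive at
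\[ \int|f|^6A^{-2}\le K^{45}\sigma^{-\epsilon}\sum_\tau\int|f_\tau|^6a_\tau^{-2}\lesssim\sigma^{-\epsilon}\|G\|_1.\qedhere \]
\end{proof}

\begin{lemma}\label{lossy}
If $G$ is normalised, $\mu\in\cM_2$, and $\alpha,\epsilon>0$, then
\[ \mu\{|f|>\alpha\}\lesssim\sigma^{-\epsilon}\alpha^{-18/5}\|G\|_1. \]
\end{lemma}

\begin{proof}
Call an exponent $q\in(3,\infty)$ \emph{good} if $\|\cR\Delta F\|_{L^q(\mu)}\lesssim\|F\|_q$ for all $F$ and all $\mu\in\cM_2$. For $\beta\geq 0$ and $r>1$, let $\mathbf E(\beta,r)$ be the statement that
\[ \mu\{|f|>\alpha\}\lesssim\sigma^{-\beta-\epsilon}\alpha^{-r}\|G\|_1 \]
for all $\sigma,\alpha,\epsilon$, all $\mu\in\cM_2$, and all normalised $G$. We show that these two kinds of estimate improve each other.

\smallskip
\emph{Step 1. If $\mathbf E(\beta,r)$ holds, then every $q\in(3+\beta,r)$ is good.}

Interpolation with \eqref{L1} gives $\int|T_\sigma G|^q\,d\mu\lesssim\sigma^{-\beta-\epsilon}\|G\|_q^q$ for all $G$. By Lemma \ref{transfer},
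\[ \|\cR\Delta F\|_{L^q(\mu)}\lesssim\sum_{\sigma\le1}\sigma^{(q-3-\beta-\epsilon)/q}\|F\|_q, \]
and the series converges for small $\epsilon$.

\smallskip
\emph{Step 2. If $q$ is good, then for all normalised $G$ and all $\mu\in\cM_2$,}
\begin{equation}\label{plankKakeya}
\int A^q\,d\mu\lesssim\sigma^{3-q-\epsilon}\|G\|_1.
\end{equation}

We have $W\lesssim\sum_{k\in\Z^3}W(k)\mathbf 1_{B(k,1)}$, and translating each $G_\tau$ by $L_\tau^{-1}k$ does not change $\|G\|_1$. By Minkowski's inequality, it therefore suffices to prove \eqref{plankKakeya} for
\[ A^0:=\sum_\tau a^0_\tau,\qquad a^0_\tau(p):=\sigma^3\int_{|x-p|_\tau\le1}|G_\tau(x)|\,dx. \]
Here $|x-p|\lesssim\sigma^{-2}$. Treating each cube in a grid of side $\sigma^{-2}$ separately, we may assume that $\mu$ and all the $G_\tau$ are supported in one cube of side $O(\sigma^{-2})$. In particular, $\|\mu\|\lesssim\sigma^{-4}$.

Recall that points $x\in\R^3$ are polynomials. For $y\in\tau$ and $u=(u_0,u_1)$, define
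\[ F(y,u):=\sigma^3\int_{\{x\,:\,|x(y)-u_0|\le4,\ |x'(y)-u_1|\le4/\sigma\}}|G_\tau(x)|\,dx. \]
The domain of integration meets the cube in volume $\lesssim\sigma^{-3}$, so $F\lesssim1$. By Fubini's theorem, $\|F\|_q^q\lesssim\|F\|_1\lesssim\sigma^3\|G\|_1$.

If $|x-p|_\tau\le1$ and $y\in\tau$, then $|x(y)-p(y)|\le3$ and $|x'(y)-p'(y)|\le2/\sigma$. So $F(y,u)\ge a_\tau^0(p)$ whenever $y\in\tau$ and $|u-(p(y),p'(y))|\le1$. Let $H$ be the convolution of $F$, in the variable $u$, with a fixed non-negative Schwartz function which is positive at the origin and has Fourier support in the unit disc. Then
\begin{equation}\label{majorant}
\sigma A^0\lesssim\cR H\quad\text{and}\quad\|H\|_q^q\lesssim\sigma^3\|G\|_1.
\end{equation}
With $2^n=\sigma^{-2}$, write $H=S_{-n}H+\sum_{-n<j\le0}\Delta_jH$. For $j\le0$, the push-forward of $2^{2j}\mu$ under $p\mapsto2^jp$ belongs to $\cM_2$. Since $q$ is good, \eqref{scaling} gives $\|\cR\Delta_jH\|_{L^q(\mu)}\lesssim\|H\|_q$. By Bernstein's inequality, also
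\[ \|\cR S_{-n}H\|_{L^q(\mu)}\lesssim\|\mu\|^{1/q}2^{-2n/q}\|H\|_q\lesssim\|H\|_q. \]
Hence $\|\cR H\|_{L^q(\mu)}\lesssim\log(2/\sigma)\|H\|_q$, and \eqref{plankKakeya} follows from \eqref{majorant}.

\smallskip
\emph{Step 3. If $q$ is good, then $\mathbf E\big(\frac{2(q-3)}{q+2},\frac{6q}{q+2}\big)$ holds.}

For any $M>0$, Step 2 and Lemma \ref{refined} give
\begin{align*}
\mu\{|f|>\alpha\}&\le\mu\{A>M\}+M^2\alpha^{-6}\int|f|^6A^{-2}\,d\mu\\
&\lesssim\sigma^{-\epsilon}\big(\sigma^{3-q}M^{-q}+M^2\alpha^{-6}\big)\|G\|_1.
\end{align*}
Choose $M$ so that $M^{q+2}=\sigma^{3-q}\alpha^6$.

\smallskip
\emph{Step 4. Conclusion.}

Since $A\lesssim\sigma^{-1}$, Lemma \ref{refined} implies $\mathbf E(2,6)$. So good exponents exist, by Step 1. If $q$ is good, then
\[ 3+\frac{2(q-3)}{q+2}=\frac{5q}{q+2}<\frac{6q}{q+2}, \]
and by Steps 3 and 1, all the exponents strictly between these two numbers are good. The infimum $q_0\ge3$ of the good exponents therefore satisfies $q_0\le5q_0/(q_0+2)$, which forces $q_0=3$.

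By Step 3, $\mathbf E(\beta,r)$ holds for arbitrarily small $\beta>0$, each time with some $r>18/5$. This proves the lemma for $\alpha\ge1$. For $\alpha<1$, it follows from \eqref{L1}.
\end{proof}

\subsection{Removing the loss}

For the part of $f$ which comes from two separated sets of directions, the factor $\sigma^{2-t}$ in Proposition \ref{planks} can be improved by a power of $\sigma$.

\begin{lemma}\label{bilinear}
For each $1<t\le2$, there are $\bar q>t+1$ and $\nu>0$ such that the following holds. Let $\mu\in\cM_t$, let $\sigma\le2^{-l_0}$, and let $G$ be normalised. If $I,I'\in\cD_{1/4}$ are distinct and non-adjacent, then
\[ \mu\{\min(|f_I|,|f_{I'}|)>\alpha\}\lesssim\sigma^{2-t+\nu}\alpha^{-\bar q}\|G\|_1,\qquad\alpha>0. \]
\end{lemma}

\begin{proof}
Let $X$ be the set on the left. Lemma \ref{lossy}, applied to $f_I$, gives
\begin{equation}\label{first}
\mu(X)\lesssim\sigma^{-\epsilon}\alpha^{-18/5}\|G\|_1.
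\end{equation}
For a second bound, tile $\R^3$ by cubes $Q$ of side $\sigma^{-2}$, so that $\mu(Q)\lesssim\sigma^{-2t}$. For $r>5/3$, H\"older's inequality, \eqref{locconst}, and Theorem \ref{Wolff} yield
\begin{align*}
\int_Q|f_If_{I'}|\,d\mu&\lesssim\mu(Q)^{1-1/r}\|\chi_Qf_I\cdot\chi_Qf_{I'}\|_r\\
&\lesssim\sigma^{2-2t(1-1/r)}\|\chi_Qf_I\|_2\|\chi_Qf_{I'}\|_2.
\end{align*}
By Cauchy--Schwarz and the bounded overlap of the sets $\Theta_\tau$,
\[ \sum_Q\|\chi_Qf_I\|_2\|\chi_Qf_{I'}\|_2\lesssim\|f_I\|_2\|f_{I'}\|_2\lesssim\|G\|_2^2\le\|G\|_1. \]
Taking $r$ close to $5/3$, we obtain
\begin{equation}\label{second}
\mu(X)\lesssim\sigma^{2-4t/5-\epsilon}\alpha^{-2}\|G\|_1.
\end{equation}

Choose $\theta\in(0,1)$ with
\[ \frac{5(t-1)}8<\theta<\frac t{10-4t}. \]
This is possible: the inequality between the outer terms is equivalent to $10t^2-31t+25>0$, and this quadratic has discriminant $-39$. The geometric mean of \eqref{first} and \eqref{second}, with weights $\theta$ and $1-\theta$, reads
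\[ \mu(X)\lesssim\sigma^{2-t+2\nu-\epsilon}\alpha^{-\bar q}\|G\|_1, \]
where $\bar q:=2+\frac85\theta>t+1$ and $2\nu:=\frac15(t-\theta(10-4t))>0$. Take $\epsilon=\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{planks}]
Let $\bar q$ and $\nu$ be as in Lemma \ref{bilinear}. We will show that for normalised $G$,
\begin{equation}\label{goal}
\mu\{|f|>\alpha\}\lesssim\sigma^{2-t}\alpha^{-\bar q}\|G\|_1,\qquad\alpha>0.
\end{equation}
Interpolation with \eqref{L1} then proves the proposition with any $q_t\in(t+1,\bar q)$.

Let $C_0$ be an absolute constant such that $|f_\tau|\le C_0$. For $\alpha\le2^{l_0+2}C_0$, the bound \eqref{goal} follows from \eqref{L1}. So assume that $\alpha>2^{l_0+2}C_0$. We may also assume that $\sigma=2^{-l_1}$ with $l_1>l_0$, since otherwise $\{|f|>\alpha\}$ is empty.

Put $\alpha_l:=\alpha/(100l^2)$. For $l_0\le l\le l_1-2$, let $\mathcal J_l$ be the family of unions of two adjacent intervals in $\cD_{2^{l+1}\sigma}$. For $J\in\mathcal J_l$, let $X_J$ be the set of points $p$ such that $\min(|f_I(p)|,|f_{I'}(p)|)>\alpha_l$ for two distinct, non-adjacent quarters $I,I'$ of $J$. We claim that
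\begin{equation}\label{selection}
\{|f|>\alpha\}\subset\bigcup_{l}\bigcup_{J\in\mathcal J_l}X_J.
\end{equation}

Suppose that $p$ lies in none of the sets $X_J$. We define sets $J_l$ for $l=l_1,l_1-1,\dots,l_0$, each of which is empty, an interval of $\cD_{2^l\sigma}$, or a union of two adjacent such intervals. Let $J_{l_1}:=[0,1]$. Given $J_{l+1}$, let $J_l$ be the union of those $I\in\cD_{2^l\sigma}$ with $I\subset J_{l+1}$ and $|f_I(p)|>\alpha_l$. By the assumption on $p$, these intervals are pairwise adjacent, so $J_l$ has the required form. At most four intervals are discarded at each step, so $|f_{J_{l+1}}(p)|\le|f_{J_l}(p)|+4\alpha_l$. Therefore
\[ |f(p)|\le2^{l_0+1}C_0+4\sum_{l\ge1}\alpha_l<\alpha, \]
which proves \eqref{selection}.

To estimate $\mu(X_J)$ for $J\in\mathcal J_l$, we rescale. Let $\sigma':=\sigma/|J|=2^{-l-2}$. For $\tau\subset J$, let $\tau':=(\tau-y_J)/|J|\in\cD_{\sigma'}$ and $G'_{\tau'}:=G_\tau\circ L_J^{-1}$. The family $G'$ is normalised. Since $L_\tau=L_{\tau'}L_J$, we have
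\[ f_\tau=(\psi_{\tau'}*G'_{\tau'})\circ L_J\quad\text{and}\quad\|G'\|_1=|J|^3\sum_{\tau\subset J}\|G_\tau\|_1. \]
By \eqref{invariance}, Lemma \ref{bilinear} applies to $G'$ and the measure $c|J|^{t+1}(L_J)_\sharp\mu$. It gives
\[ \mu(X_J)\lesssim|J|^{-t-1}\Big(\frac\sigma{|J|}\Big)^{2-t+\nu}\alpha_l^{-\bar q}\,\|G'\|_1\lesssim2^{-l\nu}l^{2\bar q}\,\sigma^{2-t}\alpha^{-\bar q}\sum_{\tau\subset J}\|G_\tau\|_1. \]
Each $\tau$ lies in at most two intervals of $\mathcal J_l$, and $\sum_l2^{-l\nu}l^{2\bar q}<\infty$. Summing over $J$ and $l$ in \eqref{selection} proves \eqref{goal}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} I. Altaf, \emph{On the measure of neighborhoods of Kakeya and truncated Nikodym sets}, arXiv:2611.30622.

\bibitem{Bo} J. Bourgain, \emph{Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{301} (1985), 499--502.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $\ell^2$ decoupling conjecture}, Ann. of Math. (2) \textbf{182} (2015), 351--389.

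\bibitem{CLPY} A. Carbery, Z. K. Li, Y. Pang, and P.-L. Yung, \emph{A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve}, arXiv:2510.04345.

\bibitem{CYZ} X. Chen, L. Yan, and Y. Zhong, \emph{On the generalized Hausdorff dimension of Besicovitch sets}, arXiv:2304.03633.

\bibitem{Co} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. \textbf{99} (1977), 1--22.

\bibitem{Er} M. B. Erdo\u{g}an, \emph{A note on the Fourier transform of fractal measures}, Math. Res. Lett. \textbf{11} (2004), 299--313.

\bibitem{FO} K. F\"assler and T. Orponen, \emph{A note on Kakeya sets of horizontal and $SL(2)$ lines}, Bull. Lond. Math. Soc. \textbf{55} (2023).

\bibitem{FS} R. J. Fern\'andez-Delgado and M. de la Salle, \emph{A construction of Kakeya sets in arbitrary dimension}, arXiv:2607.14824.

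\bibitem{G6} S. Gan, S. Guo, L. Guth, T. L. J. Harris, D. Maldague, and H. Wang, \emph{On restricted projections to planes in $\R^3$}, Amer. J. Math. \textbf{148} (2026), 915--960.

\bibitem{GHO} J. Green, T. L. J. Harris, and Y. Ou, \emph{An $L^{3/2}$ $SL_2$ Kakeya maximal inequality}, later version of \cite{Ha}.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou, and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{Ha} T. L. J. Harris, \emph{An $L^{4/3}$ $SL_2$ Kakeya maximal inequality}, arXiv:2311.14667 (2023).

\bibitem{KWZ} N. H. Katz, S. Wu, and J. Zahl, \emph{Kakeya sets from lines in $SL_2$}, Ars Inven. Anal. (2023), Paper No. 6.

\bibitem{Ke} U. Keich, \emph{On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. \textbf{31} (1999), 213--221.

\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

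\bibitem{OAI} OpenAI, \emph{The Kakeya maximal conjecture in three dimensions}, preprint (September 2026), github.com/openai/math.

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ Sobolev regularity of a restricted X-ray transform in $\R^3$}, in Harmonic analysis and its applications, Yokohama Publ., 2006, 47--64.

\bibitem{SW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier analysis on Euclidean spaces}, Princeton University Press, 1971.

\bibitem{TVV} T. Tao, A. Vargas, and L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. \textbf{11} (1998), 967--1000.

\bibitem{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem{Wo} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. (2) \textbf{153} (2001), 661--698.

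\end{thebibliography}
\end{document}
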